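\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gl}{\lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Limits of Brownian Motions on Metric Graphs]{Limits of Brownian Motions on
Metric Graphs\\ {\small Classification and Invariance Principle without Reversibility}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J25, 60J60, 60F17, 60J45}
\keywords{Metric graph, non-reversible Markov process, scale, speed measure,
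hitting time, invariance principle}

\begin{document}
\begin{abstract}
Consider a strong Markov process on a compact metric space which hits every point, and
which hits nearby points before it moves away. Neither reversibility nor a sector
condition is assumed. It is shown that these processes are Feller, and that they
correspond one-to-one to pairs of a scale and a speed measure. Two of them whose mean
hitting times are uniformly close can be coupled so that their paths are close, at a
polynomial rate under a polynomial lower volume bound. This removes reversibility from
the invariance principles of Stone and Croydon. The diffusions in the class are
characterized as limits of Brownian motions on finite metric graphs. As an application,
a diffusion with incompressible white noise drift on a resistance space is obtained as a
scaling limit.
\end{abstract}
\maketitle

\section{Introduction and Main Results}\label{sect1}
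The classical theory of regular diffusions on an interval has three parts. Every such
diffusion is described by a scale and a speed measure~\cite{Fe57}, all scales and speed
measures occur~\cite{ItMc}, and the diffusion depends continuously on them~\cite{St63}.
Kostrykin, Potthoff and Schrader~\cite{KPS3,KPS} characterized and constructed the
Brownian motions on finite metric graphs. In this article all three parts are proved for
regular Markov processes on an arbitrary compact metric space.

We begin with the result for graphs. A Brownian motion on a compact metric graph $\cG$
is a strong Markov process which is continuous up to its lifetime, and which moves on
each edge like a standard Brownian motion until it reaches a vertex. Write $f'(v_l)$ for
the derivative of $f$ at the vertex $v$ into the edge $l$.

\begin{theorem}[\cite{KPS3,KPS}]\label{thmKPS}
The Brownian motions on $\cG$ are the Feller processes with a generator of the following
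form. It acts as $f\mapsto f''/2$ on those $f\in C(\cG)$ for which $f''$ extends from the
open edges to a function in $C(\cG)$, and which satisfy
\begin{equation}\label{wentzell}
 \alpha_v f(v)-\sum_l\beta_{v,l}\,f'(v_l)+\tfrac12\gamma_v f''(v)=0
\end{equation}
at every vertex $v$. The coefficients at $v$ are arbitrary non-negative numbers with sum
one and $\alpha_v<1$.
\end{theorem}

Once $\cG$ has a cycle, these processes are typically not reversible. The theory which
goes beyond finite graphs, on the other hand, is built on reversibility.
Kigami~\cite{Ki12} associates a symmetric process with a resistance metric and a measure.
After work on trees~\cite{ALW17} and on uniformly doubling spaces~\cite{CHK17},
Croydon~\cite{Cr18} proved that this process converges when the metric and the measure do.
His theorem is now a principal tool for scaling limits of random walks on low-dimensional
random graphs, see, e.g., \cite{DMMY}. Oishi~\cite{Oi26} has obtained rates for the
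semigroups and heat kernels under two-sided volume bounds. The non-symmetric results known
to us are formulated in terms of bilinear forms. They include an axiomatic
approach~\cite{BB09}, lower order perturbations of resistance forms~\cite{HM20,It26}, and
versions of Mosco convergence~\cite{Hi98,To26}. We use no forms, and the main theorems
cover processes which have no sectorial form (section~\ref{sect7}).

Let $(K,d)$ be a compact metric space with at least two points. A \emph{process on $K$} is
a conservative, normal strong Markov process $X$ with right continuous paths and a Borel
transition function, relative to the usual augmented filtration. Set
\[
 T_A=\inf\{t\ge0: X_t\in A\},\qquad \tau_s=\inf\{t\ge0: d(X_t,X_0)\ge s\},
\]
and $T_y=T_{\{y\}}$. We call $X$ \emph{regular} if $P_x(T_y<\infty)>0$ for all $x,y$, and
if for every $s>0$
\begin{equation}\label{regular}
 P_x(T_y<\tau_s)\to1\qquad\text{uniformly as } d(x,y)\to0 .
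\end{equation}
Examples are all finite irreducible Markov chains in continuous time, Kigami's processes
on compact resistance spaces, and the Brownian motions on a connected graph $\cG$ with
all $\alpha_v=0$ and all $\beta_{v,l}>0$. The mean hitting times are denoted by
\[
 H(x,y)=E_x(T_y).
\]

A \emph{network} on a finite set $F$ is an irreducible family of rates $c(x,y)\ge0$,
$x\ne y$, which is balanced: $\sum_yc(x,y)=\sum_yc(y,x)$ for all $x$. Its Laplacian is
$\Delta f(x)=\sum_yc(x,y)(f(y)-f(x))$. Every finite irreducible chain has rates
$c(x,y)/m(x)$, where $m$ is its invariant law and $c$ is a network. A \emph{scale} on $K$
is a continuous function $a:K\times K\to\R$ vanishing on the diagonal, such that every
finite $F\subset K$ carries a network $c_F$ whose Laplacian satisfies
\begin{equation}\label{scale}
 \Delta_F\bigl(a(\cdot,y)-a(\cdot,z)\bigr)=\delta_y-\delta_z\quad\text{on $F$,}
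 \qquad y,z\in F.
\end{equation}
Its \emph{Green function} and its \emph{resistance} are
\[
 g_y(x,z)=a(x,y)+a(y,z)-a(x,z),\qquad \rho(x,y)=a(x,y)+a(y,x).
\]
Scales which differ by a function $u(x)-u(y)$ have the same $g$ and $\rho$, and we
identify them. The symmetric scales are exactly the functions $R/2$, where $R$ is a
continuous resistance metric in Kigami's sense. A \emph{speed measure} is a probability
measure on $K$ with full support.

\begin{theorem}[Classification]\label{thmA}
The formula
\begin{equation}\label{Hformula}
 H(x,y)=\int g_y(x,z)\,m(dz)
\end{equation}
defines a bijection between the laws of regular processes on $K$ and the pairs $(a,m)$ of a
scale and a speed measure. Every regular process is Feller and has the invariant law $m$.
Its scale is represented by $H$, and the commute time $\rho(x,y)=H(x,y)+H(y,x)$ is a
metric inducing the topology of $K$.
\end{theorem}

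Balls $B(x,s)$ will refer to $\rho$. Let $X$, $X'$ be regular processes on $K$, $K'$, and
let $\cC\subset K\times K'$ be a correspondence, i.e., a set which projects onto both
factors. We say that $X$ and $X'$ are \emph{$\eps$-close along $\cC$} if
\[
 |H(x,y)-H'(x',y')|\le\eps\qquad\text{for all }(x,x'),(y,y')\in\cC .
\]
Points of the two spaces are compared by
\[
 \dist(x,y')=\inf\{\rho(x,z)+\rho'(z',y'):(z,z')\in\cC\}.
\]
Our main result says that mean hitting times control the law of the whole path.

\begin{theorem}[Stability]\label{thmB}
For every $v:(0,\infty)\to(0,1]$ and every $\delta\in(0,1)$ there is an $\eps>0$ with the
following property. Let $X$ be a regular process with $m(B(x,s))\ge v(s)$ for all $x,s$.
Let $X'$ be any regular process which is $\eps$-close to $X$ along $\cC$, and let
$(x,x')\in\cC$. Then $X$ started at $x$ and $X'$ started at $x'$ can be coupled so that,
with probability at least $1-\delta$, there is an increasing homeomorphism $\theta$ of
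$\R_+$ with
\[
 |\theta(t)-t|\le\delta,\qquad \dist\bigl(X_t,X'_{\theta(t)}\bigr)\le\delta,
 \qquad 0\le t\le1/\delta .
\]
If $v(s)=\kappa s^D$ for $s\le1$, one can take $\eps=\kappa'\delta^{p}$ with
$\kappa'=\kappa'(\kappa,D)$ and $p=p(D)$.
\end{theorem}

Every regular process admits some function $v$, and nothing is assumed about the speed
measure of $X'$. As far as we know, such a rate on path space is new even for reversible
processes. The non-reversible form of the theorems of Stone and Croydon follows.

\begin{corollary}[Invariance principle]\label{corC}
Let $K_n$, $K$ be closed subsets of a compact metric space $M$, each with at least two
points, and let $X^n$ be the regular process on $K_n$ with data $(a_n,m_n)$. Suppose that
$K_n\to K$ in the Hausdorff metric, that $m_n$ converges weakly to a measure $m$ with
support $K$, and that
\[
 a_n(x_n,y_n)\to a(x,y)\qquad\text{whenever } x_n\to x,\ y_n\to y,
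\]
where $a(x,y)+a(y,x)>0$ for $x\ne y$. Then $a$ is a scale. If $x_n\to x$, then $X^n$
started at $x_n$ converges in law in the Skorokhod space $D(\R_+,M)$ to the regular
process with data $(a,m)$ started at $x$.
\end{corollary}

One may always take $a_n=H_n$. Suppose that a sequence of regular processes has a common
function $v$, and $\rho$-diameters bounded away from $0$ and $\infty$. Then the
compactness theorems of Gromov and of Arzel\`a--Ascoli give a subsequence to which the
corollary applies.

The next theorem describes the place of metric graphs in this class.

\begin{theorem}\label{thmD}
Let $X$ be a regular process on $K$, and let $F_1\subset F_2\subset\cdots$ be finite sets
with dense union. The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ has continuous paths.
\item[(b)] For every $s>0$, $\sum_{\rho(x,y)>s}c_{F_n}(x,y)\to0$ as $n\to\infty$.
\item[(c)] For every $\eps>0$ there is a Brownian motion on a compact metric graph such
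that the vertices form a finite $\eps$-dense subset of $(K,\rho)$, adjacent vertices
satisfy $\rho\le\eps$, and the mean hitting times between vertices differ from $H$ by at
most $\eps$.
\end{enumerate}
The Markov chains which these Brownian motions induce on the vertices converge in law to
$X$ as $\eps\to0$.
\end{theorem}

Finally we apply corollary~\ref{corC} to a random walk in a non-reversible random
environment. Let $c_n$ be a symmetric network on $V_n$ with edge set $E_n$, effective
resistance metric $R_n$ and a speed measure $m_n$. A divergence-free flow is a function on
oriented edges with $J(x,y)=-J(y,x)$ and $\sum_yJ(x,y)=0$. Let $J_n$ be the Gaussian
divergence-free flow with density proportional to
$\exp\bigl(-\sum_{e\in E_n}J(e)^2/2c_n(e)\bigr)$.

\begin{theorem}\label{thmE}
Suppose that the spaces $(V_n,R_n)$ are isometrically embedded in a compact space $(M,R)$,
and that $V_n\to K$, $m_n\to m$ as in corollary~\ref{corC}. Suppose that for some $C,D>0$
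each $V_n$ is covered by $Cs^{-D}$ $R$-balls of radius $s$, for all $s\le1$, and that
$\min_{e\in E_n}c_n(e)/\log(1+|E_n|)\to\infty$. Then $c_n+J_n$ is a network with
probability tending to one. Moreover, there is a random scale $a$ on $K$ such that the
quenched law of the chain with rates $(c_n+J_n)(x,y)/m_n(x)$, started at $x_n\to x$,
converges in distribution to the law of the regular process with data $(a,m)$ started at
$x$. This process has continuous paths.
\end{theorem}

The hypotheses hold, for example, for the Sierpi\'nski gasket graphs with $c_n=(5/3)^n$
and the uniform measures.

For finite chains, the recovery of the rates from the mean hitting times is
classical~\cite{KS60}, and the commute time has been studied as a non-reversible
resistance in~\cite{BF16,DS11,GL14}. The construction of a resolvent from a potential
kernel goes back to Hunt~\cite{Hu57}, and the use of the Green function $g_y$ to prove
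convergence is taken from~\cite{ALW17,Cr18}. The key new step is lemma~\ref{lemcomp}: the
resolvent \emph{density} is a Lipschitz function of the scale in the supremum norm, with
constant $4$ on every space. After a small time change, this allows us to couple two
processes exactly at the points of a Poisson process.

The process with given data is constructed in section~\ref{sect2}, and
theorem~\ref{thmA} is proved in section~\ref{sect3}. Section~\ref{sect4} contains the
coupling. Theorems~\ref{thmD} and~\ref{thmE} are proved in sections~\ref{sect5}
and~\ref{sect6}. Section~\ref{sect7} discusses densities, killing and non-compact spaces.
A technical lemma on hitting times is deferred to an appendix.

\section{Construction of the Process from Scale and Speed}\label{sect2}
In this section $a$ is a scale and $m$ is a speed measure on $K$. The supremum norm is
denoted by $\|\cdot\|$.

\subsection{Properties of scales}

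\begin{lemma}\label{lemscale}
The resistance $\rho$ is a metric inducing the topology of $K$, and
\begin{gather}
 0\le g_y(x,z)\le\min\{\rho(x,y),\rho(y,z)\},\label{gbound}\\
 |a(x,z)-a(x,z')-a(x',z)+a(x',z')|\le\min\{\rho(x,x'),\rho(z,z')\}.\label{cross}
\end{gather}
In particular, $g_y(x,z)$ is $1$-Lipschitz in $x$ and in $z$. The networks $c_F$ are
determined by $a$.
\end{lemma}

\begin{proof}
Let $F$ contain $x,y,z$. The function $g_y(\cdot,z)$ vanishes at $y$ and has the Laplacian
$\delta_y-\delta_z$. It is therefore the mean time which the chain with rates $c_F$ spends
at $z$ before it hits $y$. Thus $g\ge0$, and $\rho(y,z)=g_y(z,z)>0$ for $z\ne y$. Now
\eqref{gbound} and the triangle inequality follow from
\begin{gather}
 g_y(x,z)+g_x(y,z)=\rho(x,y),\qquad g_y(x,z)+g_z(x,y)=\rho(y,z),\label{gsum}\\
 g_y(x,z)+g_y(z,x)=\rho(x,y)+\rho(y,z)-\rho(x,z).\notag
\end{gather}
A continuous metric on a compact space induces its topology. The alternating sum
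in~\eqref{cross} equals both $g_{x'}(x,z')-g_{x'}(x,z)$ and $g_z(x,z')-g_z(x',z')$, so
\eqref{cross} follows from~\eqref{gbound}. The functions $a(\cdot,y)-a(\cdot,z)$ and the
constants span $\R^F$, so \eqref{scale} determines $\Delta_F$.
\end{proof}

Condition~\eqref{regular} does not depend on the choice of the metric on $K$. From now on
$\tau_s$ is defined with $\rho$ whenever a scale is given. We put
$v_m(s)=\inf_xm(B(x,s))$, which is positive by compactness.

\subsection{The resolvent kernel}

\begin{lemma}\label{lemres}
For every $\gl>0$ there is a function $r_\gl\ge0$ on $K\times K$, $1$-Lipschitz in each
variable, such that
\begin{gather}
 \gl\int r_\gl(x,z)\,m(dz)=\gl\int r_\gl(z,y)\,m(dz)=1,\label{r1}\\
 r_\gl(x,y)+a(x,y)-\gl\int r_\gl(x,z)\,a(z,y)\,m(dz)
   \quad\text{is independent of $y$},\label{r2}\\
 r_\gl(x,y)+a(x,y)-\gl\int a(x,z)\,r_\gl(z,y)\,m(dz)
   \quad\text{is independent of $x$},\label{r3}\\
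 \|r_\gl\|\le\eta+\frac1{\gl\,v_m(\eta)}\qquad\text{for all }\eta>0.\label{r4}
\end{gather}
\end{lemma}

\begin{proof}
First let $K$ be finite, and let $m$ be any probability vector, viewed as a diagonal
matrix. Set $r=(\gl m-\Delta)^{-1}$. This is the Green matrix of an irreducible chain
killed at rate $\gl m$, so it exists and is non-negative. We have $\Delta\mathbf 1=0$, and
balance means $\mathbf 1^T\Delta=0$. This gives~\eqref{r1}. By~\eqref{scale},
$\Delta a=I-\nu\mathbf 1^T$ for some vector $\nu$. Hence $\Delta(a\Delta-I)=0$, so that
$a\Delta=I-\mathbf 1\tilde\nu^T$ for some $\tilde\nu$. Consequently
\[
 (I-\gl rm)a=-r\Delta a=-r+r\nu\mathbf 1^T,\qquad
 a(I-\gl mr)=-a\Delta r=-r+\mathbf 1\tilde\nu^Tr,
\]
which are \eqref{r2} and~\eqref{r3}. By \eqref{r1} and~\eqref{r2}, $r(x,y)-r(x,y')$ is an
average over $z$ of $a(z,y)-a(z,y')-a(x,y)+a(x,y')$. By~\eqref{cross} it is at most
$\rho(y,y')$. The first variable is treated in the same way with~\eqref{r3}. Together
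with~\eqref{r1} this gives
\begin{equation}\label{r5}
 \|r_\gl-1/\gl\|\le\diam K .
\end{equation}

In general, choose increasing finite sets with dense union, and probability measures on
them which converge weakly to $m$. The corresponding kernels are uniformly bounded and
Lipschitz. By the Arzel\`a--Ascoli theorem their Lipschitz extensions converge uniformly
along a subsequence, and \eqref{r1}--\eqref{r3}, \eqref{r5} pass to the limit. Finally,
$r_\gl(x,\cdot)\ge r_\gl(x,y)-\eta$ on $B(y,\eta)$, so \eqref{r1} implies~\eqref{r4}.
\end{proof}

\begin{lemma}\label{lemcomp}
Let $(a,m)$ and $(a',m')$ be data on $K$ and $K'$, with kernels $r_\gl$ and $r'_\gl$. Let
$\mu$ be a coupling of $m$ and $m'$ carried by a Borel set $W\subset K\times K'$. If
$|a(x,y)-a'(x',y')|\le\eps$ for all $(x,x'),(y,y')\in W$, then for all such points and all
$\gl>0$
\[
 |r_\gl(x,y)-r'_\gl(x',y')|\le4\eps .
\]
\end{lemma}

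\begin{proof}
By means of the two projections regard $a$, $a'$, $r=r_\gl$ and $r'=r'_\gl$ as functions on
$W\times W$. For bounded Borel functions on $W\times W$ write
$(b*b')(p,q)=\int b(p,w)\,b'(w,q)\,\mu(dw)$, and define
\[
 Pb=b-\gl\,r*b,\qquad Qb=b-\gl\,b*r'.
\]
These operators commute. By~\eqref{r1} they have norm at most $2$, $P$ annihilates
functions of the second variable alone, and $Q$ annihilates functions of the first variable
alone. Therefore \eqref{r2} for $r$ and \eqref{r3} for $r'$ give
\[
 QPa=-Qr=-r+\gl\,r*r',\qquad PQa'=-Pr'=-r'+\gl\,r*r'.
\]
Hence $r'-r=PQ(a-a')$.
\end{proof}

\subsection{The process and its hitting times}
Set $U_\gl h(x)=\int r_\gl(x,y)h(y)\,m(dy)$. Let $f$ be a bounded Borel function with
$\int f\,dm=0$. We call $u$ a \emph{potential of $f$} if
$u+\int a(\cdot,z)f(z)\,m(dz)$ is constant. Potentials are continuous, and the one which
vanishes at $y$ is $\int g_y(\cdot,z)f(z)\,m(dz)$. Integrating \eqref{r2} against $f$ and
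\eqref{r3} against a bounded Borel function $h$, we find with~\eqref{r1}:
\begin{gather}
 \text{if $u$ is a potential of $f$, then }u=U_\gl(\gl u+f);\label{pot1}\\
 U_\gl h\text{ is a potential of }h-\gl U_\gl h.\label{pot2}
\end{gather}

\begin{proposition}\label{propX}
The family $(U_\gl)$ is the resolvent of a regular Feller process $X$ with invariant law
$m$, whose mean hitting times are given by~\eqref{Hformula}. If $u$ is a potential of $f$,
then
\begin{equation}\label{mart}
 u(X_t)+\int_0^tf(X_{t'})\,dt'
\end{equation}
is a martingale. For all $x\in K$ and $s,t,\eta>0$,
\begin{equation}\label{exit}
 P_x(\tau_s\le t)\le\frac{6}{s\,v_m(s/4)}\Bigl(\eta+\frac t{v_m(\eta)}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The operators $\gl U_\gl$ are Markov operators on $C(K)$, and \eqref{pot1}, \eqref{pot2}
imply the resolvent equation. Fix $x$ and $s$. Let $Z$ be a maximal $s/2$-separated subset
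of $K\setminus B(x,s)$, so that $|Z|\le1/v_m(s/4)$. By lemma~\ref{lemscale} the function
\[
 \varphi=\sum_{z\in Z}g_x(\cdot,z)
\]
is non-negative, vanishes at $x$, and is at least $s/2$ outside $B(x,s)$. By~\eqref{r2},
\[
 (I-\gl U_\gl)\,g_x(\cdot,z)=r_\gl(\cdot,z)-r_\gl(\cdot,x),
\]
and hence $\gl U_\gl\varphi(x)\le|Z|\,\|r_\gl\|$. By~\eqref{r4} this tends to zero as
$\gl\to\infty$, uniformly in $x$. Thus $\gl U_\gl h\to h$ uniformly for $h\in C(K)$. The
Hille--Yosida theorem gives a conservative Feller semigroup, and with it a quasi-left
continuous strong Markov process $X$ with c\`adl\`ag paths (e.g., \cite[Ch.~III]{RY99}).
By~\eqref{r1}, $m$ is invariant. By~\eqref{pot1},
\[
 e^{-\gl t}u(X_t)+\int_0^te^{-\gl t'}(\gl u+f)(X_{t'})\,dt'
\]
is a martingale, and \eqref{mart} follows as $\gl\to0$.

Let $f_z$ be the indicator of $B(z,\zeta)$ divided by its measure. As $\zeta\to0$, the
potential of $f_z-f_x$ which vanishes at $x$ converges uniformly to $g_x(\cdot,z)$. Since
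$E_x\int_0^tf_x(X_{t'})\,dt'\le e\|r_{1/t}\|$, optional stopping in~\eqref{mart} gives
\[
 \tfrac s2\,P_x(\tau_s\le t)\le E_x\varphi(X_{\tau_s\wedge t})\le e\,|Z|\,\|r_{1/t}\|.
\]
With~\eqref{r4} this proves~\eqref{exit}.

Let $u$ be the potential of $1-f_y$ which vanishes at $y$. By~\eqref{gbound} it differs
from the right hand side of~\eqref{Hformula} by at most $\zeta$, and $|u|\le\zeta$ on the
closed ball of radius $\zeta$ about $y$. Let $T^\zeta$ be the entrance time of this ball.
Optional stopping shows that $E_xT^\zeta=u(x)-E_xu(X_{T^\zeta})$. By quasi-left continuity
$T^\zeta\uparrow T_y$ as $\zeta\downarrow0$, which proves~\eqref{Hformula}. In particular
$H\le\rho$, and therefore
\[
 P_x(\tau_s\le T_y)\le P_x(\tau_s\le t)+\rho(x,y)/t .
\]
Together with~\eqref{exit} this shows that $X$ is regular.
\end{proof}

We record two consequences. With $\bar a(x)=\int a(x,z)\,m(dz)$, formula~\eqref{Hformula}
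reads $H(x,y)=a(x,y)+\bar a(y)-\bar a(x)$. So $H$ represents the scale $a$, and we obtain
Kemeny's identity:
\begin{equation}\label{kemeny}
 \int H(x,y)\,m(dy)\quad\text{is independent of }x .
\end{equation}
Secondly, let $\sigma_0=0$, and let $\sigma_{j+1}$ be the first time after $\sigma_j$ at
which $X$ has distance at least $s$ from $X_{\sigma_j}$. We call these the
\emph{$s$-crossing times}. Suppose that $P_x(\tau_s\le h)\le1/2$ for all $x$, and let $T$ be
a stopping time. At most $T/h+1$ indices satisfy both $\sigma_j\le T$ and
$\sigma_{j+1}-\sigma_j>h$. Hence by the strong Markov property
\begin{equation}\label{count}
 E_x\,\#\{j\ge0:\sigma_j\le T\}\le2\,(E_xT/h+1).
\end{equation}

\section{Proof of Theorem~\ref{thmA}}\label{sect3}
The process of proposition~\ref{propX} determines its data: $H$ represents the scale, and
$\gl U_\gl h\to\int h\,dm$ as $\gl\to0$ by~\eqref{r5}. It remains to show that every regular
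process $X$ arises in this way, and that it is determined by $H$. By lemma~\ref{lemA} in
the appendix, $H$ is finite and continuous.

Let $F\subset K$ be finite, $|F|\ge2$. For $x,y\in F$ put
\[
 p(x,y)=P_x\bigl(X_{T_{F\setminus\{x\}}}=y\bigr),\qquad
 \bar t(x)=E_xT_{F\setminus\{x\}}\in(0,\infty).
\]
The Markov chain with jump matrix $p$ and mean holding times $\bar t$ is the chain
\emph{induced} on $F$. For $X_0\in F$ let $Y^F_t$ be the point of $F$ which $X$ has visited
last at time $t$. The holding times of $Y^F$ are drawn from finitely many laws on
$(0,\infty)$, so its jumps do not accumulate. Since $X$ hits all points, $p$ is
irreducible. Let $\pi$ be its invariant measure with $\sum_x\pi(x)\bar t(x)=1$, and set
\[
 c_F(x,y)=\pi(x)p(x,y),\qquad m_F(x)=\pi(x)\bar t(x).
\]
Then $c_F$ is a network. For $y\in F$ the function
$u(x)=E_x\int_0^{T_y}f(Y_t^F)\,dt$ vanishes at $y$, and by the strong Markov property
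$\Delta_Fu=-m_Ff$ off $y$. Since $\Delta_Fu$ has sum zero, the choice $f=1$ gives
\begin{equation}\label{DeltaH}
 \Delta_FH(\cdot,y)=\delta_y-m_F .
\end{equation}
Thus $H$ is a scale, and the induced chain has the mean hitting times $H|_{F\times F}$.
With the Green function $g$ of this scale we get for general $f$
\begin{equation}\label{occF}
 E_x\int_0^{T_y}f(Y^F_t)\,dt=\sum_{z\in F}g_y(x,z)f(z)\,m_F(z),\qquad x,y\in F.
\end{equation}

Fix two points $o\ne o'$. Given $x,y\in K$, let $F_n$ be increasing finite sets with dense
union which contain $o,o',x,y$. The probability that $X$ avoids $F_n$ during $[t,t']$ is at
most $\sup_w\min_{z\in F_n}H(w,z)/(t'-t)$, which tends to zero. Therefore, almost surely,
\begin{equation}\label{dense}
 \text{every open time interval contains a visit to $F_n$ for all large $n$.}
\end{equation}
It follows that $Y^{F_n}_t\to X_t$ at every continuity point $t>0$ of the path. By right
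continuity these are all but countably many $t$. For $f\in C(K)$ we can thus pass to the
limit on the left hand side of~\eqref{occF} by dominated convergence. Adding the formulae
for $(o,o')$ and $(o',o)$, and using~\eqref{gsum}, we see that $m_{F_n}$ converges weakly to
the probability measure $m$ given by
\[
 \rho(o,o')\int f\,dm=E_o\int_0^{T_{o'}}f(X_t)\,dt+E_{o'}\int_0^{T_o}f(X_t)\,dt .
\]
This measure does not depend on $x,y$. By lemma~\ref{lemscale} and~\eqref{DeltaH} the
measures $m_{F_n}$ are determined by $H$, and hence so is $m$. In the limit
\begin{equation}\label{occ}
 E_x\int_0^{T_y}f(X_t)\,dt=\int g_y(x,z)f(z)\,m(dz),\qquad x,y\in K,
\end{equation}
for continuous, and then for bounded Borel $f$. The left hand side is positive if $x\ne y$
and $f$ is the indicator of a neighborhood of $x$. So $m$ has full support.

Let $u$ be a potential of $f$ for the data $(H,m)$. Then \eqref{occ} says that
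$u(x)=u(y)+E_x\int_0^{T_y}f(X_t)\,dt$. By the Markov property the process~\eqref{mart},
stopped at $T_y$, is a martingale. Apply this between the alternating visits to $o$ and
$o'$, whose times tend to infinity. As \eqref{mart} is bounded on bounded time intervals, it
is a martingale without stopping. Taking Laplace transforms,
\[
 E_x\int_0^\infty e^{-\gl t}(\gl u+f)(X_t)\,dt=u(x).
\]
By~\eqref{pot2} the resolvent of $X$ is $U_\gl$. Since $t\mapsto E_xh(X_t)$ is right
continuous for $h\in C(K)$, $X$ has the same transition function as the process with data
$(H,m)$. This completes the proof of theorem~\ref{thmA}.

\section{Coupling Two Regular Processes}\label{sect4}
Let $X$ and $X'$ be $\eps$-close along $\cC$, and let them start at $(x,x')\in\cC$. We
represent their scales by $H$ and $H'$. By the triangle inequality for hitting times,
these functions are $1$-Lipschitz in each variable.

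\subsection{Matching the speed measures}
Partition $K$ into finitely many Borel sets $A_i$ of positive measure and diameter at most
$\eps$, for example the Voronoi cells of a maximal $\eps/2$-separated set. Partition $K'$
into sets $A_j'$ in the same way. Write $i\sim j$ if $A_i\times A'_j$ meets $\cC$, let
$d_i\ge1$ be the number of such $j$, and set
\[
 W=\bigcup_{i\sim j}A_i\times A'_j,\qquad
 \mu=\sum_{i\sim j}\frac{m|_{A_i}\otimes m'|_{A'_j}}{d_i\,m'(A'_j)} .
\]
Then $W\supset\cC$, $\dist\le2\eps$ on $W$, and $X$, $X'$ are $5\eps$-close along $W$. The
first marginal of $\mu$ is $m$. The second one is $m''=w\,m'$, where $w$ is a strictly
positive function with finitely many values.

Let $\Theta$ be the inverse of $t\mapsto\int_0^tw(X'_{t'})\,dt'$, and put
$X''_t=X'_{\Theta(t)}$. This time change preserves regularity. By~\eqref{occ} with $f=w$ and
theorem~\ref{thmA}, $X''$ has the data $(H',m'')$. Since $|\rho-\rho'|\le10\eps$ along $W$,
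\begin{equation}\label{mass}
 v_{m''}(s)\ge v_m(s/2)\qquad\text{for } s\ge20\eps .
\end{equation}

\begin{lemma}\label{lemclock}
There is a universal constant $C$ such that for all $T>0$
\[
 E\sup_{t\le T}|\Theta(t)-t|^2\le C\eps\,(T+\eps).
\]
\end{lemma}

\begin{proof}
Put $N_t=\Theta(t)-t=\int_0^tf(X''_{t'})\,dt'$, where $f=1/w-1$. As $fm''=m'-m''$, a
potential of $f$ for the data $(H',m'')$ is
\[
 u(y')=\int H'(y',z')\,m''(dz')-\int H'(y',z')\,m'(dz').
\]
The second integral is constant by~\eqref{kemeny}. Choose $y$ with $(y,y')\in\cC$. The
coupling $\mu$ shows that the first integral is within $5\eps$ of $\int H(y,z)\,m(dz)$,
which is constant as well. Hence $u$ has oscillation at most $10\eps$. Since $N+u(X'')$ is a
martingale, the conditional expectation of $N_T-N_t$ given the past up to time $t$ is at
most $10\eps$ in absolute value. Therefore
\[
 EN_T^2=2E\int_0^Tf(X''_t)(N_T-N_t)\,dt\le20\eps\,E\bigl(\Theta(T)+T\bigr)
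 \le20\eps\,(2T+10\eps).
\]
Now apply Doob's inequality to $N+u(X'')-u(x')$.
\end{proof}

\subsection{Coupling at Poisson times}
Let $0=S_0<S_1<\cdots$ be the points of a Poisson process of rate $\gl$ independent of $X$.
Let $(S''_k)$ be such a sequence for $X''$.

\begin{lemma}\label{lempoisson}
For every $n$ the pairs $(X,S)$ and $(X'',S'')$ can be coupled so that, with probability at
least $1-10n\gl\eps$,
\[
 \bigl(X(S_k),X''(S''_k)\bigr)\in W\qquad\text{for }0\le k\le n .
\]
\end{lemma}

\begin{proof}
Let $r_\gl$, $r''_\gl$ be the resolvent kernels of $X$, $X''$. Consider two Markov chains
on $W$ which start at $(x,x')$, with the transition kernels
\[
 \gl\,r_\gl(y,z)\,\mu(dz,dz')\qquad\text{and}\qquad\gl\,r''_\gl(y',z')\,\mu(dz,dz')
\]
from $(y,y')$. The first coordinate of the first chain has the law of $(X(S_k))$. The second
coordinate of the second chain has the law of $(X''(S_k''))$. By lemma~\ref{lemcomp} the
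two densities differ by at most $20\gl\eps$, so the kernels have total variation distance at
most $10\gl\eps$. Hence the chains can be coupled so that they agree for $n$ steps, except
with probability at most $10n\gl\eps$. Finally, draw $(X,S)$ and $(X'',S'')$ from their
regular conditional laws given the respective coordinate sequences.
\end{proof}

The bounds in lemmas~\ref{lemclock} and~\ref{lempoisson} do not involve the state spaces
at all. The function $v$ is only needed between the Poisson times.

\subsection{Proof of theorem~\ref{thmB}}
Define successively
\begin{gather*}
 s=\frac\delta8,\qquad T=\frac4\delta,\qquad \Lambda=\frac6{s\,v(s/8)},\qquad
 \eta_0=\frac1{4\Lambda},\qquad h_0=\eta_0\,v(\eta_0/2),\\
 \eta_1=\frac{\delta h_0}{64\,T\Lambda},\qquad h_1=\eta_1\,v(\eta_1/2),\qquad
 \gl=\frac{216}{\delta^2h_1^2},\qquad n=\lceil2\gl/\delta\rceil .
\end{gather*}
Note that $h_1\le\eta_1\le\eta_0\le s/4$. With $C$ from lemma~\ref{lemclock} choose $\eps$ so
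that
\[
 20\eps\le\eta_1,\qquad 10n\gl\eps\le\delta/8,\qquad C\eps(T+\eps)\le s^2\delta/8 .
\]
If $v$ is a power function, then a constant times a power of $\delta$ satisfies these
conditions. We use the coupling of lemma~\ref{lempoisson}, and recover $X'$ from $X''$ by
undoing the time change.

By \eqref{exit} and~\eqref{mass}, both $X$ and $X''$ satisfy
$P_y(\tau_s\le h_i)\le2\Lambda\eta_i$ for all $y$ and $i=0,1$. For $i=0$ the bound equals
$1/2$. So by~\eqref{count} the expected number of $s$-crossing times in $[0,T]$ is at most
$4T/h_0$. It follows that each of the following six events fails with probability at most
$\delta/8$:
\begin{itemize}
\item for $X$, and for $X''$: $\sigma_{j+1}-\sigma_j>h_1$ whenever $\sigma_j\le T$ (by the
strong Markov property and the bound for $i=1$);
\item for $S$, and for $S''$: $|S_k-k/\gl|\le h_1/3$ for all $k\le n$ (Kolmogorov's
inequality gives the bound $9n/(\gl h_1)^2$);
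\item the event of lemma~\ref{lempoisson};
\item $|\Theta(t)-t|\le s$ for all $t\le T$.
\end{itemize}
Suppose that all of them occur. For $k<n$ the interval $(S_k,S_{k+1}]$ lies in $[0,T]$ and
has length at most $h_1$. So it contains at most one crossing time of $X$. Let $t_k$ be this
time if there is one, and $t_k=S_{k+1}$ otherwise. Put $t_{-1}=0$. Then $[t_{k-1},t_k)$
contains $S_k$ and has no crossing time in its interior. Hence
\[
 \rho\bigl(X_t,X(S_k)\bigr)\le2s\qquad\text{for }t\in[t_{k-1},t_k),\ 0\le k<n .
\]
Define $t''_k$ in the same way for $X''$. Then $|t_k-t''_k|\le h_1\le s$ and
$t_{n-1}>1/\delta$. Let $\theta_0$ be the piecewise linear homeomorphism with
$\theta_0(t_k)=t''_k$ for $-1\le k<n$, and with slope one afterwards. Set
$\theta=\Theta\circ\theta_0$, so that $X'_{\theta(t)}=X''_{\theta_0(t)}$. For
$t\le1/\delta$ we obtain $|\theta(t)-t|\le2s$ and
$\dist(X_t,X'_{\theta(t)})\le4s+2\eps\le\delta$. \qed

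\subsection{Proof of corollary~\ref{corC}}
Let $\cC_n$ consist of the pairs in $K\times K_n$ whose distance in $M$ is at most the
Hausdorff distance of $K$ and $K_n$. By compactness the hypothesis implies that $a$ is
continuous, and that $a_n-a\to0$ uniformly along $\cC_n$.

Let $F\subset K$ be finite. Choose $F_n\subset K_n$ converging to $F$ point by point, and
let $c_n$ be the network of $a_n$ on $F_n$. For $x\ne y$ in $F_n$, equation~\eqref{scale}
gives
\[
 \sum_zc_n(x,z)\bigl(g^n_y(x,x)-g^n_y(z,x)\bigr)=1 .
\]
All terms are non-negative by~\eqref{gbound}, and the term $z=y$ shows that
$c_n(x,y)\le1/\rho_n(x,y)$. So a subsequence of $(c_n)$ converges to balanced rates $c$ on
$F$ which satisfy~\eqref{scale}. Their Laplacian therefore has rank $|F|-1$. Balanced rates
allow no transitions between different communicating classes, so $c$ is irreducible. Thus
$a$ is a scale.

By~\eqref{Hformula} and the weak convergence of $m_n$, also $H_n-H\to0$ uniformly along
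$\cC_n$. We may add $(x,x_n)$ to $\cC_n$ and apply theorem~\ref{thmB} with $v=v_m$. It
remains to note that $\dist(y_n,y_n')\to0$ implies that the distance of $y_n$ and $y'_n$ in
$M$ tends to zero. Indeed, any limit point $(y,y')$ of these pairs satisfies
$\rho(y,y')=0$. \qed

\section{Proof of Theorem~\ref{thmD}}\label{sect5}
\emph{(a) implies (b).} We may assume that $F_1$ contains two points $o\ne o'$. Start $X$ at
$o$, and let $T$ be the first return to $o$ after $T_{o'}$. By \eqref{occF}
and~\eqref{gsum}, $Y^{F_n}$ spends the mean time $\rho(o,o')\,m_{F_n}(x)$ at $x$ before $T$.
Hence the mean number of its jumps from $x$ to $y$ in $(0,T]$ is
$\rho(o,o')\,c_{F_n}(x,y)$. Let $N_n$ be the number of its jumps of size greater than $s$ in
$(0,T]$. We have to show that $EN_n\to0$.

The path of $X$ is uniformly continuous on $[0,T]$. By~\eqref{dense} the longest subinterval
without a visit to $F_n$ has length tending to zero. So $N_n=0$ for large $n$, almost
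surely. Moreover, there is an $s/2$-crossing time of $X$ in each of the disjoint intervals
$(t,t']$, where $t'$ is a jump time counted by $N_n$ and $t$ is the preceding jump time of
$Y^{F_n}$, or zero. By \eqref{exit} and~\eqref{count} the number of these crossing times in
$[0,T]$ is integrable. Dominated convergence gives~(b).

\emph{(b) implies (c).} Let $V=F_n$ with $n$ large. Change $c_V$ into rates $c'$ as follows:
delete the rates between points with $\rho>\eps$, and raise all other rates slightly so that
they are positive. By~(b) we can make $\chi=2\diam K\,\sum|c_V(x,y)-c'(x,y)|$ as small as we
wish. Let $\Delta'$ be the Laplacian of $c'$. Every function $u$ on $V$ with $u(y)=0$
satisfies $u=-\sum_zg_y(\cdot,z)\Delta_Vu(z)$, and therefore
\begin{equation}\label{perturb}
 \Bigl\|u+\sum_{z\ne y}g_y(\cdot,z)\,\Delta'u(z)\Bigr\|\le\chi\,\|u\| .
\end{equation}
Let $\chi<1$, and apply this to the probability that the chain with rates $c'$ never hits
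$y$. That probability must vanish, so $c'$ is irreducible. Now let $u$ solve $u(y)=0$ and
$\Delta'u=-m_V$ off $y$. Then $u>0$ off $y$, and \eqref{occF}, \eqref{perturb} give
$\|u-H(\cdot,y)\|\le\chi\|u\|$. For small $\chi$ this is at most $\eps$.

Join any two points $v,w\in V$ with $\rho(v,w)\le\eps$ by an edge $l$ of length $\ell$. Put
\[
 \alpha_v=0,\qquad\beta_{v,l}=\ell\,c'(v,w),\qquad
 \gamma_v=m_V(v)-\ell^2\sum_wc'(v,w),
\]
where $\ell$ is so small that all $\gamma_v$ are positive. After normalizing these numbers
at each vertex, theorem~\ref{thmKPS} provides a conservative Brownian motion on this graph.
Extend $u$ to the edges by $u''=-2$. Then $u'(v_l)=(u(w)-u(v))/\ell+\ell$, so the left hand
side of~\eqref{wentzell} is a multiple of $\Delta'u(v)+m_V(v)$. It vanishes for $v\ne y$.

Let $0<\eta<\min_{v\ne y}u(v)$. Compose $u$ with a smooth function which is constant near
$0$ and is the identity on $[\eta,\infty)$. The result lies in the domain of the generator.
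By Dynkin's formula the mean time to reach $\{u\le\eta\}$ from $v\ne y$ is $u(v)-\eta$.
Since $u$ is positive off $y$ and the paths are continuous, the limit $\eta\to0$ shows that
the mean hitting time of $y$ is $u(v)$. This proves~(c).

\emph{(c) implies (a).} As in section~\ref{sect3}, the chain which the Brownian motion
induces on the vertex set has the same mean hitting times between vertices. So it is
$3\eps$-close to $X$ along $\{(x,v):\rho(x,v)\le\eps\}$, and $\rho\le\dist+3\eps$. By
theorem~\ref{thmB} these chains converge in law to $X$ in $D(\R_+,K)$, for any starting
point of $X$. They jump only along edges, that is, by at most $\eps$. Hence $X$ has
continuous paths. \qed

\section{Proof of Theorem~\ref{thmE}}\label{sect6}
We mostly drop the index $n$, and constants do not depend on it. For an edge $e=(x,y)$ write
$\nabla_ef=f(y)-f(x)$ and $\bar f_e=(f(x)+f(y))/2$. Sums over $e$ contain each edge with one
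orientation. The flow $J$ is the projection onto the divergence-free flows of a flow with
independent $N(0,c_e)$ entries. So for an antisymmetric function $\omega$ on the edges, with
$\dv\omega(x)=\sum_yc(x,y)\omega(x,y)$,
\begin{equation}\label{var}
\begin{split}
 E\Bigl(\sum_eJ_e\omega_e\Bigr)^2&=\min_f\sum_ec_e(\omega_e-\nabla_ef)^2\\
 &=\sum_ec_e\omega_e^2+\frac12\sum_{x,y}R(x,y)\dv\omega(x)\dv\omega(y).
\end{split}
\end{equation}
In particular $EJ_e^2\le c_e$, so that $P(|J_e|\ge c_e)\le2e^{-c_e/2}$. A union bound shows
that $c+J$ is a network with probability tending to one.

Give the functions modulo constants the inner product
$\cE(f,h)=\sum_ec_e\nabla_ef\,\nabla_eh$. In this section $\|\cdot\|$ denotes the
corresponding norm of vectors and operators. The \emph{dipole}
$u_{xy}=(R(\cdot,y)-R(\cdot,x))/2$ satisfies $\cE(u_{xy},h)=h(x)-h(y)$ and
$\|u_{xy}\|^2=R(x,y)$. Define an operator $A$ by
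\[
 \cE(Af,h)=2\sum_eJ_e\,\bar h_e\nabla_ef .
\]
It is well defined and antisymmetric, because $J$ is orthogonal to gradients. The Laplacian
of $c+J$ satisfies $-\sum_xh(x)\Delta f(x)=\cE((I-A)f,h)$. Choose base points $o=o_n$ which
converge in $M$. The scale of $c+J$ is then represented by
\begin{equation}\label{an}
 a_n(x,y)=g_y(x,o)=\cE\bigl((I-A)^{-1}u_{oy},u_{xy}\bigr).
\end{equation}
Antisymmetry gives $\|(I-A)^{-1}\|\le1$ and $\rho_n(x,y)=\|(I-A)^{-1}u_{xy}\|^2$. Hence
\begin{equation}\label{rhoR}
 (1+\|A\|)^{-2}R\le\rho_n\le R .
\end{equation}
In particular the functions $a_n$ are uniformly bounded and $1$-Lipschitz in each variable.

\emph{Small scales.} Let $F_0\subset F_1\subset\cdots$ be subsets of $V_n$ such that $F_k$
is $2^{-k}$-dense and $|F_k|\le C2^{kD}$. Let $P_k$ be the orthogonal projection onto the
span of the dipoles with poles in $F_k$. Its kernel consists of the functions vanishing on
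$F_k$. For an orthonormal system $(h_j)$ in this kernel, Bessel's inequality gives
$\sum_jh_j(x)^2\le2^{-k}$ for all $x$. So by~\eqref{var}
\begin{equation}\label{bessel}
 \sum_jE\,\cE(Af,h_j)^2\le4\cdot2^{-k}\|f\|^2 .
\end{equation}
Put $Z=(P_{k+1}-P_k)AP_{k+1}$. By~\eqref{bessel}, $\|EZ^*Z\|\le4\cdot2^{-k}$. For a unit
vector $h\in\ker P_k$ and any $i$, \eqref{bessel} and antisymmetry give
\[
 E\|Ah\|^2=E\|(I-P_i)Ah\|^2+E\|P_iAh\|^2\le4\cdot2^{-i}+4\,|F_i|\,2^{-k}.
\]
With $i=\lfloor k/(D+1)\rfloor$ we get $\|EZZ^*\|\le C2^{-k/(D+1)}$. Every centered
Gaussian $d_1\times d_2$ matrix satisfies
\[
 (E\|Z\|)^2\le2\log(d_1+d_2)\max\{\|EZZ^*\|,\|EZ^*Z\|\},
\]
see \cite[Theorem~4.1.1]{Tr15}. Here $d_1,d_2\le|F_{k+1}|$. Put $A_k=P_kAP_k$. Then
$\|A_{k+1}-A_k\|\le2\|Z\|$, and $A_k=A$ for large $k$. Therefore
\begin{equation}\label{tail}
 E\|A-A_k\|\le C\sum_{j\ge k}\sqrt{j+1}\;2^{-j/(2D+2)},
\end{equation}
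which tends to zero as $k\to\infty$, uniformly in $n$.

\emph{Large scales.} Fix $k$. For large $n$ we can choose $F_0,\dots,F_k$ so that they
converge point by point to fixed finite subsets of $K$. Let $f_i$ be the dipoles from one
point of $F_k$ to the other ones. By corollary~\ref{corC}, $R/2$ is a scale on $K$. So the
Gram matrix of the $f_i$ converges to a Green matrix, which is invertible. We claim that the
Gaussian matrix $(\cE(Af_i,f_j))$ converges in law. It suffices to show that \eqref{var}
converges for every fixed linear combination $\omega$ of the functions $\bar f_j\nabla f_i$.

Consider the signed measures
\[
 \Gamma_{ij}(x)=\frac12\sum_yc(x,y)\bigl(f_i(y)-f_i(x)\bigr)\bigl(f_j(y)-f_j(x)\bigr).
\]
They have bounded total variation, and
\[
 2\int h\,d\Gamma_{ij}=\cE(f_ih,f_j)+\cE(f_jh,f_i)-\cE(f_if_j,h).
\]
If $h$ is constant, or a dipole with converging poles, each term on the right is a
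difference of point values, and converges. Dipoles and constants span a dense subspace of
$C(K)$, since its closure contains all potentials for the data $(R/2,m)$, and hence the range
of $U_\gl$. So $\Gamma_{ij}$ converges weakly. We have
$|\nabla_ef_i|\le R(e)\le1/c_e\to0$, and thus
\[
 \sum_ec_e\,\bar f_j\bar f_{j'}\nabla_ef_i\,\nabla_ef_{i'}
 =\int f_jf_{j'}\,d\Gamma_{ii'}+o(1)
\]
converges. Furthermore $\dv(\bar f_j\nabla f_i)=f_j\dv\nabla f_i+\Gamma_{ij}$ converges
weakly, because $\dv\nabla u_{xy}=\delta_y-\delta_x$. This proves the claim.

\emph{Conclusion.} Replace $A$ by $A_k$ in~\eqref{an}. By the claim, the resulting values
at finitely many converging pairs $(x_n,y_n)$ converge jointly in law. By the resolvent
identity the replacement changes~\eqref{an} by at most $\diam M\,\|A-A_k\|$.
With~\eqref{tail} it follows that the finite dimensional distributions of $a_n$ converge,
and that $\|A\|$ is tight. The Lipschitz extensions of $a_n$ to $M\times M$ are tight in
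$C(M\times M)$. So the restriction $a$ to $K\times K$ of a subsequential limit has a law
which does not depend on the subsequence.

By Skorokhod's representation we may assume that $a_n$ and $\|A\|$ converge almost surely
along a further subsequence. By~\eqref{rhoR}, $a(x,y)+a(y,x)>0$ for $x\ne y$.
Corollary~\ref{corC} now shows that $a$ is a scale and that the quenched laws converge. The
jumps of the chains have size at most $\max_e1/c_e\to0$, so the limit has continuous
paths. \qed

\section{Discussion of Densities, Killing and Non-compact Spaces}\label{sect7}
Reversible regular processes have continuous transition densities~\cite{Ki12}. This fails in
general, so corollary~\ref{corC} cannot be upgraded to a local limit theorem. The following
example is in the spirit of Berg's semigroups on the infinite torus~\cite{Be76}.

Let $K=\prod_k\Z/n_k\Z$, and let the coordinates of $X$ be independent Poisson processes of
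rates $n_k^{3/2}$. Let $\psi(\xi)$ be the L\'evy exponent at the character $\xi$. Suppose that
the last non-trivial component of $\xi$ is the $k$-th one, with frequency $j$,
$0<|j|\le n_k/2$. If $(n_k)$ grows fast enough, then $|\psi(\xi)|\ge3\sqrt{n_k}\,|j|$, and
$\sum_{\xi\ne1}|\psi(\xi)|^{-1}<\infty$. The mean hitting times of the first $k$ coordinates
are partial sums of the uniformly convergent series
\[
 H(x,y)=\sum_{\xi\ne1}\frac{1-\xi(x-y)}{\psi(\xi)} .
\]
Since $\operatorname{Re}\psi>0$, we have $H(x,y)+H(y,x)>0$ for $x\ne y$. By
corollary~\ref{corC}, $X$ is regular and $m$ is the Haar measure. The $k$-th coordinate of
$X_t-X_0$ is within $n_k^{7/8}$ of $tn_k^{3/2}$, except with probability at most
$tn_k^{-1/4}$. This event has Haar measure at most $3n_k^{-1/8}$. By the Borel--Cantelli
lemma, the law of $X_t$ is singular with respect to $m$ for every $t$. In particular $X$
satisfies no sector condition in $L^2(m)$. Otherwise its semigroup would be analytic, would
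map $L^2$ into $U_1L^2\subset L^\infty$, and would have densities.

Killing can be included because jumps are allowed. One adds the cemetery as an isolated
point, from which the process returns to a fixed point after an exponential time. In this
way all Brownian motions on a connected compact graph with positive $\beta_{v,l}$ become
regular processes. Traps and one-way vertices are not regular and are not covered.

Corollary~\ref{corC} also gives non-compact limits, by localization as in~\cite{Cr18}. Let
$X^n$ be chains with rates $c_n(x,y)/m_n(x)$ on finite subsets of a proper metric space,
started at $o_n\to o$. Here $c_n$ is a network with scale $a_n$, and $m_n$ is a finite
measure. Normalization plays no role, since $(ka,m/k)$ and $(a,m)$ describe the same process.
Deleting the time spent outside the ball of radius $s$ about $o$ gives, by~\eqref{occ}, the
chain with the restricted scale and measure. Suppose that corollary~\ref{corC} applies to
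these restrictions for a sequence of radii $s\to\infty$.

Let $L^n_t$ be the time spent at $o_n$ up to time $t$, divided by $m_n(o_n)$. Its value at
the exit from the ball is exponentially distributed, with mean $\ell_n(s)$, say. Assume that
\[
 \lim_{s\to\infty}\liminf_{n\to\infty}\ell_n(s)=\infty .
\]
For reversible chains this is Croydon's resistance growth condition. We have
$EL^n_T\le e\,r^n_{1/T}(o_n,o_n)$, which is bounded in $n$ by the argument for~\eqref{r4}.
Hence the probability of leaving the ball before time $T$ is small for large $s$ and $n$.
Until that exit, $X^n$ coincides with the restricted chain. So the laws of $X^n$ form a
Cauchy sequence in the Prokhorov metric, and converge.

\appendix
\section{On the Mean Hitting Times}

\begin{lemma}\label{lemA}
For a regular process, $H$ is finite and continuous on $K\times K$.
\end{lemma}

\begin{proof}
Fix $y$, and let $z\ne y$. Choose $t$ with $q=P_z(T_y\le t)>0$, and put $s=d(z,y)$. Under
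$P_z$ we have $\tau_s\le T_y$. So the strong Markov property at $T_x$ gives
\[
 q\le P_z(T_x\ge\tau_s)+P_x(T_y\le t).
\]
By~\eqref{regular}, $P_x(T_y\le t)\ge q/2$ for all $x$ near $z$. To treat $x$ near $y$, take
$w\ne y$. By what we have just shown, there are $t',q'>0$ with $P_x(T_w\le t')\ge q'$ near
$y$. Since $P_x(T_y<T_w)\to1$ as $x\to y$, we get $P_x(T_y\le t')\ge q'/2$ near $y$. By
compactness $\inf_xP_x(T_y\le t)>0$ for some $t$. Hence $H(\cdot,y)$ is bounded.

The strong Markov property gives $H(x,y)\le H(x,z)+H(z,y)$. For continuity it is therefore
enough to show that $H(x,y)\to0$ as $x,y\to z$. Fix $w\ne z$. Then
\[
 H(x,w)=E_x(T_y\wedge T_w)+P_x(T_y<T_w)\,H(y,w).
\]
Add the same equation with $x$ and $y$ interchanged. This yields
\[
 E_x(T_y\wedge T_w)\le\|H(\cdot,w)\|\,\bigl(P_x(T_w<T_y)+P_y(T_w<T_x)\bigr),
\]
which tends to zero by~\eqref{regular}. Consequently
\begin{align*}
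 H(x,y)&=E_x(T_y\wedge T_w)+P_x(T_w<T_y)\,H(w,y)\\
       &\le o(1)\,\bigl(1+H(w,z)+H(z,y)\bigr).
\end{align*}
The choice $x=z$ shows that $H(z,y)\to0$ as $y\to z$. Inserting this into the last
inequality proves the claim.
\end{proof}

\end{document}
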